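\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[mathscr]{eucal}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^d}
\newcommand{\Rec}{\mathcal R}
\newcommand{\Pm}{\mathscr P^-}
\newcommand{\Pp}{\mathscr P^+}
\newcommand{\Kr}{\mathcal K}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{A}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\begin{document}

\title{The exact range of Hessian integrability\\ for fully nonlinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent For an arbitrary uniformly elliptic operator $F$, we characterize the exponents $1<p<\infty$ for which viscosity solutions of $F(D^2u)=f$ obey interior $W^{2,p}$ estimates. They form an open interval $(p_-,p_+)$ that depends only on the recession functions of $F$. The upper endpoint is set by the homogeneous recession equation, and the lower one by its periodic cell problem. If the recession function has $C^{1,1}$ estimates, as in the theorem of Pimentel and Teixeira, then $p_+=\infty$, and their range $p>d$ is replaced by the exact range $p>p_-$. We also give the best bound for $p_-$ in terms of the ellipticity of the recession function. It is attained by Pucci's operators, and it can lie below $d/2$, where there is no maximum principle with $L^p$ data.
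\end{abstract}

\section{Introduction}

This article concerns viscosity solutions of
\begin{equation}\label{eq}
F(D^2u)=f(x)\quad\text{in }B_1\subset\R^d,\qquad d\ge2,
\end{equation}
where $F$ is uniformly elliptic, $F(0)=0$, and $f$ is continuous. We say that $F$ \emph{has $W^{2,p}$ estimates} if there is a constant $C$ such that every bounded solution with $f\in L^p(B_1)$ lies in $W^{2,p}(B_{1/2})$ and satisfies
\begin{equation}\label{est}
\|u\|_{W^{2,p}(B_{1/2})}\le C\left(1+\|u\|_{L^\infty(B_1)}+\|f\|_{L^p(B_1)}\right).
\end{equation}
Our purpose is to find, for each $F$, all $p\in(1,\infty)$ with this property. The additive constant is unavoidable when hypotheses are made only on large matrices; see Remark \ref{additive}.

Caffarelli \cite{Caf} proved such estimates for $p>d$ when the homogeneous equation has $C^{1,1}$ estimates. By the Evans--Krylov theorem this covers convex and concave operators, and the singular solutions of Nadirashvili and Vl\u{a}du\c{t} \cite{NV} show that some hypothesis is needed. Pimentel and Teixeira \cite[Theorem 1.1]{PT} showed that, for $p>d$, it is enough to require $C^{1,1}$ estimates of the \emph{recession function}
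\[
F^*(M)=\lim_{\mu\to0}F_\mu(M),\qquad F_\mu(M):=\mu F(\mu^{-1}M).
\]
Other results under conditions at infinity, including global ones, can be found in \cite{Kry,BOW,Hua,BSFR}. Li and Zhang \cite{LZ} weakened the regularity that Caffarelli's theorem asks of the homogeneous equation.

Data in $L^p$ with $p<d$ were first treated by Escauriaza \cite{Esc}, by means of the improved maximum principle of Fabes and Stroock \cite{FS}. The optimal exponent in that principle was the subject of a conjecture of Pucci. It was settled in the plane in \cite{AIM}, and recently in all dimensions by Chen, Trudinger and Wang \cite{CTW} and by Hung and Wu \cite{HW}. For coefficients with eigenvalues in $[\lambda,\Lambda]$, the threshold found in \cite{CTW} is $\max\{d/2,\kappa(d,\Lambda/\lambda)\}$, with $\kappa$ as in \eqref{kappa} below. This is the limit of Escauriaza's approach. It cannot pass $d/2$, and it sees only the ellipticity constants of $F$.

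We now introduce the two numbers that decide the question. The limit $F^*$ need not exist, so we call a recession function any locally uniform limit of $F_{\mu_j}$ with $\mu_j\to0$, and we write $\Rec$ for the set of these. Let $\T=\R^d/\mathbb Z^d$. For a uniformly elliptic $G$ and $f\in C(\T)$, there is exactly one constant $\mean f_G$ for which the cell problem
\begin{equation}\label{cell}
G(D^2\phi)=f-\mean f_G\quad\text{in }\T
\end{equation}
has a viscosity solution. If $G$ is linear, $\mean f_G$ is the mean of $f$.

Let $p_-$ be the infimum of the $s\ge1$ for which there is $C$ with
\begin{equation}\label{pminus}
|\mean f_H|\le C\|f\|_{L^s(\T)}\qquad\text{for all }H\in\Rec,\ f\in C(\T).
\end{equation}
Let $p_+$ be the supremum of the $q>1$ for which there is $C$ with
\begin{equation}\label{pplus}
\|D^2h\|_{L^q(B_{1/2})}\le C\|h\|_{L^\infty(B_1)}\qquad\text{whenever }H\in\Rec,\ H(D^2h)=0\text{ in }B_1.
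\end{equation}
If there is no such $q$, we put $p_+=1$. The main result makes no structural assumption on $F$.

\begin{theorem}[Exact range]\label{main}
Let $F$ be uniformly elliptic with $F(0)=0$, and let $1<p<\infty$. The following are equivalent.
\begin{enumerate}
\item[(i)] $F$ has $W^{2,p}$ estimates.
\item[(ii)] $p_-<p<p_+$.
\item[(iii)] $p<p_+$, and there is $C$ such that
\begin{equation}\label{CZ}
\|D^2\phi\|_{L^p(\T)}\le C\|H(D^2\phi)\|_{L^p(\T)}\qquad\text{for all }H\in\Rec,\ \phi\in C^\infty(\T).
\end{equation}
\end{enumerate}
When they hold, $\|u\|_{L^\infty(B_1)}$ can be replaced by $\|u\|_{L^1(B_1)}$ in \eqref{est}.
\end{theorem}

In particular, the admissible exponents form an interval, and the estimate fails at each endpoint that lies in $(1,\infty)$. We have no closed formula for $p_-$ for a general operator, but we can give its largest value for given ellipticity. Consider the Krawtchouk polynomials
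\[
\Kr_m(x;\theta,n)=\sum_{i=0}^m\binom mi\binom xi\binom ni^{-1}(-\theta)^{-i},\qquad 0\le m\le n,\quad 0<\theta<1.
\]
Let $\xi_m(\theta)$ be the smallest zero of $\Kr_m(\cdot\,;\theta,d)$, and for $K\ge1$ put
\begin{equation}\label{kappa}
\kappa(d,K)=\max_{1\le m\le d-1}\xi_m\left(\frac{mK}{mK+d-m}\right).
\end{equation}
The term $m=1$ equals $dK/(K+d-1)$. One has $1\le\kappa<d$, and $\kappa(d,K)\to1$ as $K\to1$.

\begin{theorem}[Optimal lower exponent]\label{explicit}
If every recession function of $F$ is $(\lambda_*,\Lambda_*)$-elliptic, then $p_-\le\kappa(d,\Lambda_*/\lambda_*)$. Equality holds if $F^*$ exists and is one of the Pucci operators $\mathscr P^\pm_{\lambda_*,\Lambda_*}$.
\end{theorem}

The two theorems give the sharp form of the result of Pimentel and Teixeira.

\begin{corollary}\label{cor}
Suppose that $F^*$ exists, is $(\lambda_*,\Lambda_*)$-elliptic and has $C^{1,1}$ estimates. For $1<p<\infty$, the operator $F$ has $W^{2,p}$ estimates if and only if $p>p_-$. In particular, it has them for every $p>\kappa(d,\Lambda_*/\lambda_*)$. If $F^*=\mathscr P^\pm_{\lambda_*,\Lambda_*}$, they fail for every $1<p\le\kappa(d,\Lambda_*/\lambda_*)$.
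\end{corollary}

No restriction $p>d/2$ appears, and the ellipticity constants of $F$ itself do not affect the range. To our knowledge, the full range was not known even for Pucci's equations. The number $\kappa$ is due to Chen, Trudinger and Wang \cite{CTW}, and our proof of Theorem \ref{explicit} adapts their method to the torus. The main new point is Theorem \ref{main}, which turns a bound on the single number $\mean f_H$ into a Hessian estimate, and conversely.

Section \ref{setting} fixes the setting and outlines the argument, and Section \ref{examples} gives examples. Section \ref{tools} collects measure estimates. The approximation lemma is proved in Section \ref{approximation}, Theorem \ref{main} in Section \ref{proofmain}, and Theorem \ref{explicit} in Section \ref{optimal}.

\section{Assumptions and outline of the proof}\label{setting}

Let $\mathcal S(d)$ be the space of symmetric matrices, with the Frobenius norm $|M|$. If $M$ has eigenvalues $\nu_i$, with positive and negative parts $\nu_i^\pm\ge0$, the Pucci operators are
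\[
\Pm_{\lambda,\Lambda}(M)=\lambda\sum\nu_i^+-\Lambda\sum\nu_i^-,\qquad \Pp_{\lambda,\Lambda}(M)=-\Pm_{\lambda,\Lambda}(-M).
\]
We usually omit the subscripts. An operator $G$ is \emph{$(\lambda,\Lambda)$-elliptic} if $G(0)=0$ and
\[
\Pm(M-N)\le G(M)-G(N)\le\Pp(M-N)\qquad\text{for all }M,N\in\mathcal S(d).
\]
There are two standing assumptions.

\begin{assumption}
The operator $F$ is $(\lambda,\Lambda)$-elliptic.
\end{assumption}

\begin{assumption}
Right-hand sides are continuous. Equations and inequalities for continuous functions are understood in the viscosity sense of \cite{CC}.
\end{assumption}

A constant is \emph{universal} if it depends only on $d,\lambda,\Lambda$. By the Arzel\`a--Ascoli theorem, $\Rec$ is nonempty and compact for locally uniform convergence, and the distance from $F_\mu$ to $\Rec$ tends to $0$ with $\mu$. The set $\Rec$ is invariant under $H\mapsto H_\mu$ for every $\mu>0$.

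We use the standard theory of the cell problem \eqref{cell}; see \cite{Eva}. By the comparison principle, if $G(D^2\psi)\le f-c$ for some periodic $\psi$, then $\mean f_G\ge c$. The same holds with both inequalities reversed. Moreover,
\begin{equation}\label{meanscale}
|\mean f_G|\le\|f\|_{L^\infty},\qquad \mean f_{G_\mu}=\mu\mean{f/\mu}_G.
\end{equation}
By the Krylov--Safonov estimates and stability, $\mean f_{G_j}\to\mean f_G$ whenever $(\lambda,\Lambda)$-elliptic operators $G_j$ converge to $G$ locally uniformly.

\subsection{Outline of the proof}

Theorem \ref{main} rests on two propositions. The first leads from the cell problem to Hessian estimates.

\begin{proposition}\label{propA}
Let $1<p<p_+$, and let $s\in[1,p)$ or $s=\infty$. Suppose that $G\in\Rec\cup\{F\}$ satisfies
\begin{equation}\label{meanbound}
|\mean g_G|\le C_0\left(1+\|g\|_{L^s(\T)}\right)\qquad\text{for all }g\in C(\T).
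\end{equation}
Then every solution of $G(D^2u)=f$ in $B_1$ satisfies
\[
\|u\|_{W^{2,p}(B_{1/2})}\le C\left(1+\|u\|_{L^1(B_1)}+\|f\|_{L^{\max\{p,s\}}(B_1)}\right),
\]
where $C$ depends only on $F,p,s,C_0$.
\end{proposition}

For $s=\infty$, hypothesis \eqref{meanbound} always holds. The second proposition goes in the opposite direction, and gains in the exponent.

\begin{proposition}\label{propB}
Let $1<p<p_+$ and assume \eqref{CZ}. Then \eqref{meanbound} holds for $G=F$, with some $s\in(1,p)$ and some $C_0$.
\end{proposition}

The arguments of \cite{Caf,Esc,PT} approximate $u$ uniformly by a solution of a homogeneous equation. This is impossible when $f$ is small only in $L^s$ with $s<d/2$. We use the cell problem to build two smooth functions $W^\pm\ge0$ that absorb $f$, in the sense that $u-W^+$ is almost a subsolution and $u+W^-$ is almost a supersolution. These barriers may be very large, but they are small in measure, and so are their Hessians. That is enough for Caffarelli's iteration, once touching paraboloids are replaced by affine approximation in $L^\gamma$ for a small $\gamma>0$.

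To prove Proposition \ref{propB}, we truncate Hessians at every height. This lowers the exponent in \eqref{CZ} and transfers the inequality from $\Rec$ to $F$. We then test it on functions that oscillate in a thin slab. Both steps need $p>1$.

\section{Examples}\label{examples}

\begin{example}[Linear recession function]
If $F^*$ is linear, then $p_-=1$ and $p_+=\infty$. This applies to the perturbed special Lagrangian operator $\epsilon\tr M+\sum\arctan\nu_i$ considered in \cite{PT}. Here Theorem \ref{main} recovers the range of the linear Calder\'on--Zygmund theory.
\end{example}

\begin{example}[Two linear operators]
Let $F^*=\max\{L_1,L_2\}$, where $L_i(M)=\tr(A_iM)$ and $A_i>0$. By the Evans--Krylov theorem, $p_+=\infty$. At each matrix one of $L_1,L_2$ equals $F^*$, so Plancherel's theorem gives
\[
c\int_{\T}|D^2\phi|^2\le\int_{\T}L_1(D^2\phi)L_2(D^2\phi)\le C\int_{\T}|F^*(D^2\phi)|\,|D^2\phi|.
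\]
This is the coercivity used by Brezis and Evans \cite{BE}. It gives \eqref{CZ} for $p=2$, and so $p_-<2$ by Theorem \ref{main}. Thus $F$ has $W^{2,p}$ estimates for all $2\le p<\infty$, and for some $p<2$, whatever the dimension and the ellipticity constants.
\end{example}

\begin{example}[Pucci's operators]
Let $F=\Pp_{\lambda,\Lambda}$ with $\lambda<\Lambda$. For $p>1$, estimate \eqref{est} holds exactly when $p>\kappa(d,\Lambda/\lambda)$, and this threshold exceeds $1$. Yet \eqref{est} holds for $p=1$: multiply
\[
\tfrac12(\Lambda+\lambda)\Delta u+\tfrac12(\Lambda-\lambda)\sum|\nu_i(D^2u)|=f
\]
by a cutoff function and integrate by parts. So the restriction $p>1$ in Theorem \ref{main} is needed.
\end{example}

\section{Some measure estimates}\label{tools}

For a ball $B$, write $\|v\|_{r,B}=(|B|^{-1}\int_B|v|^r)^{1/r}$, with the usual meaning when $r=\infty$. The Hardy--Littlewood maximal operator is denoted by $\mathcal M$. We recall four known facts, in which $e\ge0$ is bounded and continuous, and the constants $\gamma\in(0,1)$, $\epsilon_0>0$ and $C$ are universal.
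\begin{enumerate}
\item[(F1)] \emph{Weak Harnack inequality} \cite[Theorem 4.8]{CC}. If $v\ge0$ and $\Pm(D^2v)\le e$ in $B_{2r}$, then $\|v\|_{\gamma,B_r}\le C(\inf_{B_r}v+r^2\|e\|_{d,B_{2r}})$.
\item[(F2)] \emph{Local maximum principle} \cite[Theorem 4.8]{CC}. If $\Pp(D^2v)\ge-e$ in $B_{2r}$, then $\sup_{B_r}v\le C(\|v^+\|_{\gamma,B_{2r}}+r^2\|e\|_{d,B_{2r}})$.
\item[(F3)] \emph{The $W^{2,\epsilon}$ estimate} \cite{Lin}, \cite[Lemma 7.8]{CC}. Let $\Pm(D^2v)\le e$ in $B_4$ and $\|v\|_{L^\infty}+\|e\|_{L^d}\le a$, and let $t>0$. For all $x\in B_1$ outside a set of measure at most $C(a/t)^{\epsilon_0}$, there is an affine $\ell$ with $\ell(x)=v(x)$ and $v\ge\ell-t|\cdot-x|^2$ in $B_4$.
\item[(F4)] A solution of $G(D^2u)=f$, with $G$ uniformly elliptic, has a second order Taylor expansion at almost every point, and the equation holds there \cite{CCKS}. If $u\in W^{2,1}_{\rm loc}$, the pointwise and weak Hessians agree almost everywhere.
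\end{enumerate}

From now on $\gamma$ is fixed. Define
\[
E(u,B_r(x))=r^{-2}\min_{\ell\text{ affine}}\|u-\ell\|_{\gamma,B_r(x)},\qquad u^\#_\rho(x)=\sup_{0<r\le\rho}E(u,B_r(x)).
\]
Both quantities satisfy the triangle inequality up to a universal factor. If $B\subset B'$ have comparable radii, then $E(u,B)\le CE(u,B')$. Maximal functions of this type are studied in \cite{DS}. We need only the following properties.

\begin{lemma}\label{sharp}
If $u\in W^{2,1}(B_\rho(x))$, then $u^\#_\rho(x)\le C\sup_{r\le\rho}\|D^2u\|_{1,B_r(x)}$. If $u$ is $C^2$, then $|D^2u|\le Cu^\#_\rho$. If $u$ is continuous and $2|z|\le\rho$, then
\begin{equation}\label{second}
|u(x+z)+u(x-z)-2u(x)|\le C|z|^2\left(u^\#_\rho(x+z)+u^\#_\rho(x)+u^\#_\rho(x-z)\right).
\end{equation}
\end{lemma}

\begin{proof}
The first claim is Poincar\'e's inequality. On polynomials of degree at most two, $\|\cdot\|_{\gamma,B}$ is comparable to $\|\cdot\|_{\infty,B}$. The second claim follows from this by letting $r\to0$.

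For the third, let $\ell_{y,r}$ attain the minimum in $E(u,B_r(y))$. Then $|\ell_{y,r}-\ell_{y,r/2}|\le Cr^2u^\#_\rho(y)$ on $B_{r/2}(y)$, and $\ell_{y,r}(y)\to u(y)$ as $r\to0$. Summing gives $|u(y)-\ell_{y,r}(y)|\le Cr^2u^\#_\rho(y)$. For $y\in\{x,x\pm z\}$, compare $\ell_{y,|z|}$ with $\ell=\ell_{x,2|z|}$ on $B_{|z|}(y)$. We obtain $|u(y)-\ell(y)|\le C|z|^2(u^\#_\rho(y)+u^\#_\rho(x))$, and \eqref{second} follows.
\end{proof}

The reason for using a small exponent $\gamma$ is that a one-sided differential inequality then controls $u^\#$.

\begin{lemma}\label{super}
Let $v\ge0$ and $\Pm(D^2v)\le e$ in $B_{4\rho}$, and suppose that $\rho^{-2}\inf_{B_\rho}v+\|e\|_{d,B_{4\rho}}\le a$, where $a>0$. Then
\[
|\{x\in B_\rho: v^\#_\rho(x)>t\}|\le C(a/t)^{\epsilon_1}|B_\rho|\qquad\text{for all }t>0,
\]
with universal $C$ and $\epsilon_1\in(0,1)$.
\end{lemma}

\begin{proof}
We may assume that $\rho=a=1$ and $t\ge1$. The function $\tilde v=\min\{v,\sqrt t\}$ satisfies the same differential inequality as $v$. Apply (F3) to $\tilde v$, (F1) to $v$, and the weak type inequality to $e^d\mathbf 1_{B_4}$. Outside a set of measure $Ct^{-\epsilon_1}$, each $x\in B_1$ has an affine $\ell$ such that
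\[
v(x)=\tilde v(x)=\ell(x),\qquad v\ge\tilde v\ge\ell-t|\cdot-x|^2\ \text{ in }B_4,\qquad \mathcal M(e^d\mathbf 1_{B_4})(x)\le t^d.
\]
For $r\le1$, the supersolution $v-\ell+4tr^2$ is nonnegative in $B_{2r}(x)$ and equals $4tr^2$ at $x$. Hence (F1) gives $E(v,B_r(x))\le Ct$.
\end{proof}

\section{Approximation along the recession path}\label{approximation}

We first replace the solution of the cell problem by smooth barriers.

\begin{lemma}\label{smooth}
Let $G$ be uniformly elliptic, $g\in C(\T)$ and $\eta>0$. There are $\psi^\pm\in C^\infty(\T)$ and a continuous $e\ge0$ with $\|e\|_{L^d(\T)}\le\eta$ such that
\[
G(D^2\psi^+)\le g-\mean g_G+e,\qquad G(D^2\psi^-)\ge g-\mean g_G-e.
\]
\end{lemma}

\begin{proof}
A suitable inf-convolution $\tilde\phi$ of the solution of the cell problem is periodic and semiconcave, and satisfies $G(D^2\tilde\phi)\le g-\mean g_G+\eta/2$ almost everywhere. The Hessians of its mollifications $\tilde\phi_\tau$ are bounded above uniformly in $\tau$, and converge almost everywhere to the Alexandrov Hessian of $\tilde\phi$. So the functions $(G(D^2\tilde\phi_\tau)-g+\mean g_G)^+$ are uniformly bounded, and their upper limit is at most $\eta/2$ almost everywhere. Their $L^d$ norm is therefore at most $\eta$ for small $\tau$. This gives $\psi^+$, and sup-convolution gives $\psi^-$. Finally, replace $\eta$ by $\eta/2$ and add the two errors.
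\end{proof}

Set $r_0=1/20$. In the next lemma, the source is assumed small only as measured by the cell problem.

\begin{lemma}[Approximation lemma]\label{approx}
Let $1<q<p_+$. There is $C_1$ such that for every $N\ge1$ there is $\delta>0$ with the following property. Let $G\in\Rec\cup\{F_\mu:\mu\le\delta\}$, and suppose that
\[
G(D^2u)=f\ \text{ in }B_1,\qquad E(u,B_1)\le1.
\]
Suppose also that $|f|\le g$ in $B_{1/4}$, where $0\le g\in C(\T)$ and $|\mean{\pm g}_G|\le\delta$. Then
\[
|\{x\in B_{r_0}:u^\#_{r_0}(x)>N\}|\le C_1N^{-q}.
\]
\end{lemma}

\begin{proof}
Let $G_j,u_j,f_j,g_j$ satisfy the hypotheses with $\delta_j\to0$. It suffices to prove that, along a subsequence,
\begin{equation}\label{goal}
\limsup_{j\to\infty}|\{x\in B_{r_0}:(u_j)^\#_{r_0}>N\}|\le CN^{-q},
\end{equation}
with $C$ depending only on $F$ and $q$. The lemma then follows by contradiction, with $C_1=2C$. We may assume that $G_j\to H\in\Rec$. After subtracting affine functions, we have $\|u_j\|_{\gamma,B_1}\le1$.

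\medskip\noindent\textbf{Step 1} (Barriers). Apply Lemma \ref{smooth} to $-g_j$ and to $g_j$. We obtain smooth periodic functions $W_j^\pm$ with $\min W_j^\pm=0$, and continuous $e_j\ge0$ tending to $0$ in $L^d(\T)$, such that
\begin{equation}\label{barriers}
G_j(D^2W_j^+)\le-g_j+e_j,\qquad G_j(-D^2W_j^-)\ge g_j-e_j.
\end{equation}
In particular $\Pm(D^2W_j^\pm)\le e_j$. Use (F1) and Lemma \ref{super} on a ball containing a period cell, and then Lemma \ref{sharp} and \eqref{barriers}. This gives
\begin{equation}\label{small}
W_j^\pm\to0\ \text{ in }L^\gamma(\T),\qquad (W_j^\pm)^\#_{r_0}\to0,\quad D^2W_j^\pm\to0,\quad g_j\to0\ \text{ in measure}.
\end{equation}
Put $v_j=u_j-W_j^+$ and $w_j=u_j+W_j^-$. Since the barriers are smooth, ellipticity and \eqref{barriers} give
\[
v_j\le u_j\le w_j,\qquad \Pp(D^2v_j)\ge-e_j,\qquad \Pm(D^2w_j)\le e_j\qquad\text{in }B_{1/4}.
\]
By (F2), the functions $v_j$ and $-w_j$ are bounded above on compact subsets of $B_{1/4}$, uniformly in $j$. On $B_{1/5}$ the bound is universal for large $j$.

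\medskip\noindent\textbf{Step 2} (A continuous limit). We claim that, along a subsequence, there is $h\in C(B_{1/4})$ with
\begin{equation}\label{onesided}
v_j\le h+o(1),\qquad w_j\ge h-o(1)\qquad\text{locally uniformly in }B_{1/4}.
\end{equation}
For a ball $B\Subset B_{1/4}$, let $M_j(B)=\sup_Bv_j$ and $m_j(B)=\inf_Bw_j$. Fix a center, and let $\omega_j(r)$ be $M_j-m_j$ on the ball of radius $r$ about it. On the ball of radius $2r$, the functions $M_j-v_j$ and $w_j-m_j$ are nonnegative supersolutions whose sum is at least $\omega_j(2r)$. Applying (F1) to both, we get
\[
\omega_j(2r)\le C\bigl(\omega_j(2r)-\omega_j(r)\bigr)+o(1).
\]
By iteration, $\limsup_j\omega_j(r)^+\to0$ as $r\to0$.

Since $w_j-v_j\to0$ in measure, we have $m_j(B')\le M_j(B)+o(1)$ whenever $B$ and $B'$ intersect. In particular $M_j(B)$ and $m_j(B)$ are bounded. Pass to a subsequence along which they converge, to $M(B)$ and $m(B)$, for all balls with rational center and radius. For each $x$, the intervals $[m(B),M(B)]$ with $B\ni x$ intersect pairwise, and their lengths tend to $0$ as $B$ shrinks to $x$. Let $h(x)$ be their unique common point. Then $m(B)\le h\le M(B)$ on $B$. So $h$ is continuous, and \eqref{onesided} follows by a finite covering.

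By \eqref{small} and \eqref{onesided}, each of $u_j,v_j,w_j$ converges to $h$ in $L^\gamma_{\rm loc}(B_{1/4})$. Also, $|h|\le C$ in $B_{1/5}$.

\medskip\noindent\textbf{Step 3} (The limit equation). Let $P$ be a quadratic polynomial with $H(D^2P)\ge0$. The equation for $u_j$ and ellipticity give
\begin{equation}\label{test}
\Pm\bigl(D^2(w_j-P)\bigr)\le\tilde e_j:=\bigl(f_j-G_j(D^2P-D^2W_j^-)\bigr)^+\qquad\text{in }B_{1/4}.
\end{equation}
By \eqref{small}, $\tilde e_j\to0$ in measure. By \eqref{barriers}, $\tilde e_j\le e_j+C|D^2P|$. Therefore
\begin{equation}\label{testsmall}
\tilde e_j\to0\quad\text{in }L^d(B_{1/4}).
\end{equation}

Suppose that such a $P$ touches $h$ strictly from below at $x$. By \eqref{onesided}, $w_j-P\ge c>0$ on a small sphere about $x$, for large $j$. The Alexandrov--Bakelman--Pucci estimate \cite[Theorem 3.2]{CC}, with \eqref{test} and \eqref{testsmall}, gives $w_j-P\ge c-o(1)$ inside the sphere. Hence $h-P\ge c$ there, which is false at $x$. Thus $h$ is a supersolution of $H(D^2h)=0$. The symmetric argument with $v_j$ shows that it is a subsolution. Now \eqref{pplus}, Lemma \ref{sharp} and the maximal theorem give
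\begin{equation}\label{hbound}
\|h^\#_{r_0}\|_{L^q(B_{r_0})}\le C\|D^2h\|_{L^q(B_{1/10})}\le C.
\end{equation}

\medskip\noindent\textbf{Step 4} (Small scales). Fix $\eta\in(0,1)$. By (F4) and Vitali's covering theorem, there are finitely many disjoint balls $B^i=B_{\rho_i}(x_i)\subset B_{r_0}$, with $\rho_i\le r_0/4$, that cover $B_{r_0}$ up to measure $\eta$, and quadratic polynomials $P_i$, such that
\[
H(D^2P_i)=0,\qquad |h-P_i|\le\eta\rho_i^2\ \text{ in }B_{4\rho_i}(x_i).
\]
For large $j$, the function $w_j-P_i+2\eta\rho_i^2$ is nonnegative in $B_{4\rho_i}(x_i)$, and its infimum on $B^i$ is at most $4\eta\rho_i^2$. By \eqref{test} and \eqref{testsmall}, Lemma \ref{super} applies to it with $a=5\eta$. The lemma also applies to $h-P_i+2\eta\rho_i^2$, with $e=0$. Since
\[
u_j-h=(w_j-P_i)-(h-P_i)-W_j^-,
\]
we find that $(u_j-h)^\#_{\rho_i}\le C$ on $B^i$, outside a set of measure $C\eta^{\epsilon_1}|B^i|+o(1)$. Here $C$ is universal.

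For $\min_i\rho_i\le r\le r_0$ and $x\in B_{r_0}$, the quantity $E(u_j-h,B_r(x))$ tends to $0$ uniformly, by Step 2. Sum over $i$, let $j\to\infty$, and then let $\eta\to0$. We obtain
\[
|\{x\in B_{r_0}:(u_j-h)^\#_{r_0}>C\}|\to0.
\]
Together with \eqref{hbound} and Chebyshev's inequality, this proves \eqref{goal}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

The first proof below is Caffarelli's level set iteration \cite{Caf}, applied to $E$.

\begin{proof}[Proof of Proposition \ref{propA}]
Fix $q\in(p,p_+)$. For a cube $Q$, let $B_Q$ be the concentric ball whose radius $r_Q$ is $20\sqrt d$ times the side of $Q$. Let $Q_0$ be a cube centered in $B_{1/2}$ with $r_{Q_0}=1/4$. The balls $B_Q$ of nested dyadic subcubes of $Q_0$ are nested. With $\delta'\in(0,1)$ to be chosen, put
\[
J(Q)=E(u,B_Q)+\frac1{\delta'}\|f\|_{s,B_Q},\qquad V(x)=\sup_{Q\ni x}J(Q),\qquad \mathfrak m(x)=\sup_{Q\ni x}\|f\|_{s,B_Q},
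\]
where $Q$ runs over the dyadic subcubes of $Q_0$. If $\hat Q$ is the parent of $Q$, then $J(Q)\le C_2J(\hat Q)$, with $C_2\ge1$ universal.

Let $t\ge t_0:=J(Q_0)+1/\delta'$. The set $\{V>t\}$ is the disjoint union of the maximal cubes $Q_i$ with $J(Q_i)>t$, and these satisfy $J(Q_i)\le T:=C_2t$. Fix one of them, write $B_{Q_i}=B_r(x_0)$, and set
\[
\tilde u(y)=\frac{u(x_0+ry)}{Tr^2},\qquad \tilde f(y)=\frac{f(x_0+ry)}T.
\]
Then $G_{1/T}(D^2\tilde u)=\tilde f$, $E(\tilde u,B_1)\le1$ and $\|\tilde f\|_{s,B_1}\le\delta'$. Let $\zeta\in C_c(B_{1/2})$ satisfy $0\le\zeta\le1$ and $\zeta=1$ on $B_{1/4}$, and let $g$ be the periodic extension of $\zeta|\tilde f|$. By \eqref{meanscale} and \eqref{meanbound},
\[
|\mean{\pm g}_{G_{1/T}}|\le C_0\left(T^{-1}+\|g\|_{L^s(\T)}\right)\le CC_0\delta'.
\]
Given $N\ge1$, Lemma \ref{approx} therefore applies if $\delta'$ is small enough. Since $Q_i\subset B_{r_0r}(x_0)$, it shows that $u^\#_{r_0r}\le NT$ on $Q_i$, outside a set of measure $C_3N^{-q}|Q_i|$.

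Take $x\in Q_i$ outside that set, and a dyadic cube $Q\ni x$. If $Q$ strictly contains $Q_i$, then $E(u,B_Q)\le t$. If $Q\subset Q_i$ and $2r_Q>r_0r$, then $E(u,B_Q)\le CE(u,B_{Q_i})\le Ct$. In the remaining case $B_Q\subset B_{2r_Q}(x)$ gives $E(u,B_Q)\le CNt$. Summing over $i$, we obtain
\begin{equation}\label{level}
|\{V>C_4Nt\}|\le C_3N^{-q}|\{V>t\}|+|\{\mathfrak m>\delta't\}|\qquad\text{for }t\ge t_0,
\end{equation}
where $C_3$ and $C_4\ge1$ do not depend on $N$ or $\delta'$.

Choose $N$ so that $(C_4N)^pC_3N^{-q}\le1/2$, and then fix $\delta'$. Multiply \eqref{level} by $t^{p-1}$, integrate up to a finite height, absorb the first term on the right, and let the height tend to infinity. This gives
\[
\|V\|_{L^p(Q_0)}\le C\left(t_0+\|\mathfrak m\|_{L^p(Q_0)}\right)\le C\left(1+\|u\|_{L^1(B_1)}+\|f\|_{L^{\max\{p,s\}}(B_1)}\right).
\]
When $s<p$, the last step uses the maximal theorem in $L^{p/s}$.

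If $\rho$ is the side of $Q_0$, then $u^\#_\rho\le CV$ almost everywhere in $Q_0$. By \eqref{second}, the second difference quotients of $u$, in every direction, are bounded in $L^p$ on compact subsets of the interior of $Q_0$ by $C\|V\|_{L^p(Q_0)}$. Since $p>1$, the same bound holds for $\|D^2u\|_{L^p(Q_0)}$. A covering of $B_{1/2}$ and the inequality $\|u\|_{W^{2,p}}\le C(\|D^2u\|_{L^p}+\|u\|_{L^1})$ finish the proof.
\end{proof}

We turn to Proposition \ref{propB}. In its proof, norms and integrals are taken over $\T$. The next lemma uses the truncation technique of Lewis \cite{Lew}, with a different recession function at each height.

\begin{lemma}\label{trunc}
If \eqref{CZ} holds for some $p>1$, then there are $s\in(1,p)$ and $C$ such that
\begin{equation}\label{CZF}
\|D^2\phi\|_{L^s}\le C\left(1+\|F(D^2\phi)\|_{L^s}\right)\qquad\text{for all }\phi\in C^\infty(\T).
\end{equation}
\end{lemma}

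\begin{proof}
By density, \eqref{CZ} holds on $W^{2,p}(\T)$. Put $X=D^2\phi$ and $g=\mathcal M|X|$, so that $|X|\le g$. For $x,y$ in the closed periodic set $\{g\le t\}$ one has \cite{BH}
\[
|D\phi(y)-D\phi(x)|\le Ct|y-x|,\qquad |\phi(y)-\phi(x)-D\phi(x)\cdot(y-x)|\le Ct|y-x|^2.
\]
Whitney's extension \cite[Chapter VI]{Ste}, carried out with a periodic family of cubes, yields $\phi^t\in W^{2,\infty}(\T)$ with $|D^2\phi^t|\le Ct$ and $D^2\phi^t=X$ almost everywhere on $\{g\le t\}$. If that set is empty, take $\phi^t=0$.

Let $\epsilon\in(0,1)$. There is $t_\epsilon>0$ such that, for each $t\ge t_\epsilon$, some $H\in\Rec$ is within $\epsilon$ of $F_{1/t}$ on the unit ball. Then $H_t\in\Rec$, and
\[
|F(M)-H_t(M)|\le C\min\{|M|,\epsilon t\}\qquad\text{for }|M|\le t.
\]
Applying \eqref{CZ} to $H_t$ and $\phi^t$, we get
\[
\int_{\{g\le t\}}|X|^p\le C\int_{\{g\le t\}}|F(X)|^p+C\int\min\{|X|,\epsilon t\}^p+Ct^p|\{g>t\}|\qquad\text{for }t\ge t_\epsilon.
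\]
Let $(1+p)/2\le s<p$ and $\bar g=\max\{g,t_\epsilon\}$. Multiply by $(p-s)t^{s-p-1}$ and integrate over $t>t_\epsilon$. Using $|F(X)|\le C\bar g$ and the maximal theorem in $L^s$, we find
\begin{equation}\label{lewis}
\int|X|^p\bar g^{\,s-p}\le C\int|F(X)|^s+C\left(\epsilon^{p-s}+p-s\right)\int|X|^s,
\end{equation}
with $C$ independent of $s$ and $\epsilon$.

Suppose that $\|X\|_{L^s}\ge t_\epsilon$. Then $\|\bar g\|_{L^s}\le C\|X\|_{L^s}$. H\"older's inequality
\[
\int|X|^s\le\left(\int|X|^p\bar g^{\,s-p}\right)^{s/p}\left(\int\bar g^{\,s}\right)^{1-s/p}
\]
shows that the left side of \eqref{lewis} is at least $c\int|X|^s$, with $c>0$ independent of $s$ and $\epsilon$. Choose first $s$ close to $p$, and then $\epsilon$ small, so that the last term of \eqref{lewis} is absorbed. In all cases $\|X\|_{L^s}\le t_\epsilon+C\|F(X)\|_{L^s}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propB}]
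Take $s$ from Lemma \ref{trunc}, and let $\Pi=\operatorname{diag}(1,0,\dots,0)$. We claim that
\begin{equation}\label{slab}
|c|\le C\left(1+\|F(c\Pi+D^2\phi)\|_{L^s}\right)\qquad\text{for all }c\in\R,\ \phi\in W^{2,s}(\T).
\end{equation}
We may assume that $\phi$ is smooth. Put $X=c\Pi+D^2\phi$. Let $\chi(x_1)$ be smooth and periodic, with $0\le\chi\le1$ and mean $\theta\in(0,1)$, and let $a(x_1)$ be periodic with $a''=\chi-\theta$. For integers $n\to\infty$, the functions $\psi_n=ca(x_1)+n^{-2}\chi(x_1)\phi(nx)$ satisfy
\[
D^2\psi_n=\chi(x_1)X(nx)-c\theta\Pi+O(1/n).
\]
Apply \eqref{CZF} to $\psi_n$ and let $n\to\infty$. Then let $\chi$ tend to the indicator of an interval of length $\theta$. Since $F$ is Lipschitz and $F(0)=0$, we obtain
\[
\theta^{1/s}\|X\|_{L^s}\le C\left(1+\theta|c|+\theta^{1/s}\|F(X)\|_{L^s}\right).
\]
The mean of $X$ is $c\Pi$, so $\|X\|_{L^s}\ge|c|$. As $s>1$, we can fix $\theta$ with $C\theta\le\theta^{1/s}/2$. This proves \eqref{slab}.

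Now let $f\in C(\T)$. For each $c$, let $\alpha(c)$ be the constant for which $F(c\Pi+D^2\phi)=f-\alpha(c)$ has a periodic solution. By comparison, the difference quotients of $\alpha$ lie in $[-\Lambda,-\lambda]$. Also $\alpha(0)=\mean f_F$. Hence $\alpha(c)=0$ for some $c$ with $|\mean f_F|\le\Lambda|c|$.

For this $c$, the function $cx_1^2/2+\phi$ solves \eqref{eq} in $\R^d$. Proposition \ref{propA}, in its version for bounded data, gives $\phi\in W^{2,p}(\T)$. By (F4) the equation holds almost everywhere. So \eqref{slab} yields $|\mean f_F|\le C(1+\|f\|_{L^s})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with an observation. If an operator $G$ has $W^{2,p}$ estimates, apply them to $\mu^{-1}n^{-2}\phi(nx)$, where $\phi\in C^\infty(\T)$, and let $n\to\infty$. This gives
\begin{equation}\label{periodic}
\|D^2\phi\|_{L^p(\T)}\le C\left(\mu+\|G_\mu(D^2\phi)\|_{L^p(\T)}\right)\qquad\text{for all }\mu>0.
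\end{equation}

\emph{(ii) implies (iii).} Choose $s\in(p_-,p)$. By Proposition \ref{propA}, all $H\in\Rec$ have $W^{2,p}$ estimates with a common constant. Use \eqref{periodic} with $G=H_{1/\mu}\in\Rec$, and let $\mu\to0$.

\emph{(iii) implies (i) and (ii).} By Proposition \ref{propB}, $F$ satisfies \eqref{meanbound} for some $s<p$. Proposition \ref{propA} then gives (i), with the $L^1$ norm of $u$ on the right. By \eqref{meanscale}, we also have $|\mean f_{F_\mu}|\le C_0(\mu+\|f\|_{L^s})$. Letting $\mu\to0$ along subsequences gives \eqref{pminus}. Thus $p_-\le s<p$.

\emph{(i) implies (iii).} Inequality \eqref{CZ} follows from \eqref{periodic} with $G=F$. It remains to show that $p<p_+$. Let $H=\lim F_{\mu_j}\in\Rec$, and let $h\in C(\overline B_1)$ solve $H(D^2h)=0$. Solve $F_{\mu_j}(D^2h_j)=0$ in $B_1$ with $h_j=h$ on $\partial B_1$. By equicontinuity up to the boundary, stability and uniqueness, $h_j\to h$ uniformly. Applying \eqref{est} to $h_j/\mu_j$ and passing to the limit, we get
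\begin{equation}\label{limit}
\|D^2h\|_{L^p(B_{1/2})}\le C\|h\|_{L^\infty(B_1)}.
\end{equation}
Rescale this inequality, subtract an affine function, and use (F2) and Poincar\'e's inequality. For every solution of $H(D^2h)=0$ in $B_1$ we obtain
\[
\|D^2h\|_{p,B_r(x)}\le C\|D^2h\|_{1,B_{4r}(x)}\qquad\text{whenever }B_{4r}(x)\Subset B_1,
\]
with $C$ independent of $H$ and $h$. Gehring's lemma \cite[Chapter V]{Gia} improves the exponent on the left to some $q>p$, independent of $H$ and $h$. Together with \eqref{limit} and a covering, this gives \eqref{pplus}. Hence $p<p_+$.
\end{proof}

\begin{remark}\label{additive}
The estimate in \cite[Theorem 1.1]{PT} is displayed without the additive constant, but it has to be read with one. Indeed, \cite{NV} gives a uniformly elliptic equation with a nonzero solution $w$ that is homogeneous of a degree in $(1,2)$. By homogeneity, $w$ solves the equation of every recession function of that operator. Let $G$ be one of them, with constants $(\lambda,\Lambda)$, and put $F=\max\{G,\Pp_{\lambda/2,2\Lambda}-1\}$. Then $F^*$ is convex, and $F=G$ near $0$. An estimate without additive constant would hold uniformly for all $F_\mu$. As in \eqref{limit}, it would pass to their limits as $\mu\to\infty$. These limits have $w$ as a solution, but $w\notin W^{2,p}(B_{1/2})$ for large $p$.
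\end{remark}

\section{The optimal exponent for given ellipticity}\label{optimal}

In this section we prove Theorem \ref{explicit}. The function $\Phi$ below, the use of Morse inequalities and an obstacle, the reduction to two eigenvalues, and the matrices in the lower bound all appear in \cite{CTW}. Earlier related ideas are \v{S}ver\'ak's quasiconvex functions \cite{Sve} and the staircase laminates of \cite{AFS}. The main theorems of \cite{CTW} concern the Dirichlet problem and require $p>d/2$, so we give a complete proof of the periodic statement that we need.

Throughout, $\mathscr P^\pm$ have constants $(\lambda_*,\Lambda_*)$, and $K=\Lambda_*/\lambda_*$.

\subsection{Algebraic preliminaries}

Let $\sigma_j$ be the elementary symmetric functions and let $\Gamma_k=\{\nu:\sigma_1(\nu),\dots,\sigma_k(\nu)>0\}$. We use the same notation for matrices, through their eigenvalues. The cone $\Gamma_k$ is convex and contains the positive definite matrices, and its closure is $\{\sigma_1,\dots,\sigma_k\ge0\}$. Deleting an entry of a vector in $\Gamma_k$ leaves a vector in $\Gamma_{k-1}$; see \cite{CNS}. If $\nu\in\overline\Gamma_k$ is arranged in decreasing order, repeated deletion of the largest entry gives
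\begin{equation}\label{cone}
\sum_{i\ge k}\nu_i\ge0,\qquad |\nu_i|\le d\nu_k\ \text{ for }i\ge k,\qquad \sigma_j(\nu)\ge\nu_1\cdots\nu_j\ \text{ for }j<k.
\end{equation}

We relate $\theta\in(0,1)$ and $\beta>0$ by $\theta=1/(1+\beta)$. Let $\nu^{n,m}$ be the vector with $n-m$ entries $1$ and $m$ entries $-\beta$. The polynomials $\Kr_m=\Kr_m(\cdot\,;\theta,n)$ are orthogonal for the weights $\pi_j=\binom nj\theta^j(1-\theta)^{n-j}$ on $\{0,\dots,n\}$. Their generating function and recurrence are \cite[Section 9.11]{KLS}
\begin{gather}
\sigma_j(\nu^{n,m})=\binom nj\Kr_m(j),\label{gen}\\
x\Kr_j=\theta(n-j)(\Kr_j-\Kr_{j+1})+(1-\theta)j(\Kr_j-\Kr_{j-1}).\label{rec}
\end{gather}
By the general theory of orthogonal polynomials \cite[Chapter III]{Sze}, the zeros of $\Kr_m$ are simple and lie in $(0,n)$, and each interval $[j,j+1]$ with $j\in\mathbb Z$ contains at most one of them. The smallest zero decreases strictly with $m$. It is continuous in $\theta$, and it is nondecreasing in $\theta$, because it is the minimum of $\sum j\,r(j)^2\pi_j/\sum r(j)^2\pi_j$ over nonzero polynomials $r$ of degree less than $m$. The separation of the zeros has the following consequence.
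\begin{enumerate}
\item[(Z)] If $\Kr_m(j)>0$ for $j=0,\dots,k-1$, then $\Kr_m>0$ on $(-\infty,k-1]$. If moreover $\Kr_m(k)\ge0$, and $\Kr_m(p)>0$ for some $p\in(k,k+1)$, then $\Kr_m>0$ on $(-\infty,p]$.
\end{enumerate}

For $x\notin\mathbb Z$, $t>0$ and a vector $\nu$ of any length, put
\[
S_x(\nu;t)=(-1)^{\lfloor x\rfloor}\sum_{j\ge0}\frac{(-1)^j\sigma_j(\nu)\,t^{x-j}}{x-j}.
\]
Zero entries of $\nu$ do not affect $S_x$. Partial fractions and \eqref{gen} give
\begin{equation}\label{two}
S_x(\nu^{n,m};1)=\frac{n!\,\Kr_m(x;\theta,n)}{\prod_{j=0}^n|x-j|}\qquad\text{for }-1<x<n+1.
\end{equation}

Fix a noninteger $p\in(\kappa(d,K),d)$, and let $k=\lfloor p\rfloor\ge1$. For $\nu\in\overline\Gamma_k\subset\R^d$, let $b(\nu)$ be the $k$th largest entry. Define
\[
\Phi(\nu)=S_p(\nu;b(\nu))\ \text{ if }b(\nu)>0,\qquad \Phi(\nu)=0\ \text{ if }b(\nu)=0.
\]
This function is homogeneous of degree $p$. By \eqref{cone}, $|\Phi|\le C|\nu|^{k-1}b^{p-k+1}$, so it is continuous. By \eqref{two}, $\Phi(I)>0$. Finally,
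\begin{equation}\label{dt}
\partial_tS_p(\nu;t)=(-1)^kt^{p-d-1}\prod_{i=1}^d(t-\nu_i).
\end{equation}
The sign of this derivative shows that
\begin{equation}\label{window}
S_p(\nu;t)\le\Phi(\nu)\qquad\text{if }b(\nu)>0,\quad\#\{i:\nu_i>t\}\le k,\quad\#\{i:\nu_i\ge t\}\ge k-1.
\end{equation}

\begin{lemma}\label{matrix}
We have $\Phi\le0$ on $\partial\Gamma_k$, and $\Phi(M)\le C\bigl(\Pm(M)^+\bigr)^p$ on $\overline\Gamma_k$.
\end{lemma}

\begin{proof}
Suppose that $\Phi$ has a positive maximum on a compact set $Z\subset\overline\Gamma_k$. Among the maximizers, choose $\nu$ with the largest value of $\sum_j\sigma_j(\nu)^2$, and let $t=b(\nu)>0$. If we slightly move some entries of $\nu$ that have pairwise distinct values, at most one of them crosses $t$. So \eqref{window} applies to the new vector.

It follows that no such motion can stay in $Z$ while $(\sigma_1,\dots,\sigma_d)$ runs through a nontrivial segment centered at its initial value. Indeed, $S_p(\cdot\,;t)$ would be affine on the segment and maximal at the center, hence constant. By \eqref{window}, all points of the segment would be maximizers. This contradicts the choice of $\nu$.

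Suppose now that the first claim fails. Take $Z=\partial\Gamma_k\cap\{\sigma_1=1\}$ if $k\ge2$, and $Z=\{\sigma_1=0,\ \sigma_2=-1\}$ if $k=1$. By \eqref{cone}, $\sigma_j(\nu)>0$ for $j<k$. So near $\nu$ the set $Z$ is defined by fixing two of the $\sigma_j$. If $\nu$ had three distinct entries, their three elementary symmetric functions would be local coordinates, on which all the $\sigma_j$ depend affinely. The two constraints would leave a segment, which is impossible. Hence $\nu$ takes at most two values. Since $t>0$ and $\sigma_k(\nu)=0$, we have $\nu=t\nu^{d,m}$ for some $\beta>0$ and $1\le m<d$. By \eqref{two}, $\Kr_m(p)>0$. Then \eqref{gen} and (Z) give $\sigma_k(\nu)>0$, a contradiction.

For the second claim, choose $K'>K$ with $\kappa(d,K')<p$. It suffices to show that $\Phi>0$ implies $K'\sum\nu_i^-<\sum\nu_i^+$, since this inequality gives $\Pm(M)\ge c|M|$. Suppose that the implication fails at some vector. Let $Z$ consist of the vectors in $\overline\Gamma_k$ with the same values of $\sum\nu_i^+$ and $\sum\nu_i^-$. By the first claim, the chosen maximizer $\nu$ lies in $\Gamma_k$. Two distinct positive entries could be moved with their sum fixed and their product varying, which gives a forbidden segment. The same holds for two distinct negative entries. After scaling, $t=1$ and $\nu$ has $l\ge k$ entries $1$, $m\ge1$ entries $-\beta$, and possibly some zeros.

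Suppose that there is a zero. Replace a pair $(1,0)$ by $(1-\tau,\tau)$, with $\tau>0$ small. The vector stays in $Z$, and $S_p(\cdot\,;1)$ changes by
\[
\tau(1-\tau)\,S_{p-2}(\nu^{l+m-1,m};1).
\]
By deletion, $\sigma_j(\nu^{l+m-1,m})>0$ for $j\le k-1$. Since $-1<p-2<k-1$, the change is positive by \eqref{gen}, (Z) and \eqref{two}. By \eqref{window}, this contradicts maximality.

Therefore $\nu=\nu^{d,m}$ with $K'm\beta\ge d-m$, that is, $\theta\le mK'/(mK'+d-m)$. Now \eqref{gen}, \eqref{two} and (Z) give $p<\xi_m(\theta)\le\kappa(d,K')$, a contradiction.
\end{proof}

\subsection{Integral inequalities on the torus}

\begin{lemma}\label{morse}
If $\psi\in C^{1,1}(\T)$ and $X=I+D^2\psi\in\overline\Gamma_k$ almost everywhere, then $\int_{\T}\Phi(X)\ge\Phi(I)$.
\end{lemma}

\begin{proof}
After mollifying $\psi$ and multiplying it by a factor slightly below $1$, we may assume that $\psi$ is smooth and that $b(X)\ge\tau$ for some $\tau\in(0,1)$. By \eqref{dt},
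\[
\Phi(X)=S_p(X;\tau)+\int_\tau^\infty t^{p-d-1}D_t(X)\,dt,\qquad D_t(X):=(-1)^k\det(tI-X)\mathbf 1_{\{t<b(X)\}}.
\]
Each $\sigma_j$ is a null Lagrangian, so $\int S_p(X;\tau)=S_p(I;\tau)$. It remains to show that $\int D_t(X)\ge D_t(I)$ for $t\ne1$.

For almost every $y$, the function $(t-1)|x|^2/2-\psi(x)-y\cdot x$ on $\R^d$ has finitely many critical points, all nondegenerate. Its Hessian is $tI-X$. Let $c_i(y)$ be the number of critical points of index $i$. At infinity the function tends to $+\infty$ if $t>1$, and to $-\infty$ if $t<1$. Put $i_0=0$ in the first case and $i_0=d$ in the second. The Morse inequalities \cite{Mil} state that
\[
\sum_ic_i(y)z^i=z^{i_0}+(1+z)\sum_{i=0}^{d-1}a_iz^i,\qquad a_i\ge0.
\]
Hence $\sum_{i\ge k}(-1)^{i-k}c_i(y)$ is at least $0$ if $t>1$, and at least $(-1)^{d-k}$ if $t<1$.

The map $x\mapsto(t-1)x-D\psi(x)$ induces a map from $\T$ to $\R^d/(t-1)\mathbb Z^d$. The preimages of the class of $y$ correspond bijectively to the critical points above. Where $tI-X$ is invertible, $t<b(X)$ means that its index is at least $k$. The area formula therefore gives
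\[
\int_{\T}D_t(X)\,dx=\int_{\R^d/(t-1)\mathbb Z^d}\ \sum_{i\ge k}(-1)^{i-k}c_i(y)\,dy\ge D_t(I).\qedhere
\]
\end{proof}

\begin{lemma}\label{obstacle}
There is $c>0$ such that $\|\Pm(I+D^2\phi)^+\|_{L^p(\T)}\ge c$ for all $\phi\in C^\infty(\T)$.
\end{lemma}

\begin{proof}
The cone $\overline\Gamma_k$ is an intersection of half-spaces $\{M:\tr(AM)\ge0\}$ with $A$ positive definite. Call $\chi\in C(\T)$ admissible if $\tr(A(I+D^2\chi))\ge0$ in distributions for all these $A$. The admissible class contains the constants. It is preserved by translations, averages, maxima and uniform limits.

Let $\psi$ be the supremum of the admissible functions below $\phi$. Translating the competitors shows that $\psi$ is Lipschitz. By Dini's theorem it is a uniform limit of finite maxima of competitors, so it is admissible. For a large $C$, the function $\frac12(\psi(\cdot+z)+\psi(\cdot-z))-C|z|^2$ is a competitor for every $z$. Hence $\psi$ is semiconcave. Since also $\Delta\psi\ge-d$, we have $\psi\in C^{1,1}(\T)$.

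Let $x_0$ be a point with $\psi(x_0)<\phi(x_0)$ at which $\psi$ has a second order Taylor polynomial $P$. Then $I+D^2P\in\partial\Gamma_k$. Otherwise, for small $\eta$ and then small $r$, we could replace $\psi$ in $B_r(x_0)$ by $\max\{\psi,P+\eta(r^2/2-|x-x_0|^2)\}$ and obtain a larger competitor. On the set $\{\psi=\phi\}$ we have $D^2\psi=D^2\phi$ almost everywhere. Lemmas \ref{morse} and \ref{matrix} now give
\[
0<\Phi(I)\le\int_{\T}\Phi(I+D^2\psi)\le C\int_{\T}\bigl(\Pm(I+D^2\phi)^+\bigr)^p.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
\textbf{Step 1} (Upper bound). Let $H$ be $(\lambda_*,\Lambda_*)$-elliptic, and suppose that $a:=\mean f_H/(d\Lambda_*)$ is positive. Lemma \ref{smooth} gives a smooth $\psi^+$, and an error $e$ that is as small as we like in $L^d$, with
\[
\Pm(aI+D^2\psi^+)\le H(D^2\psi^+)+ad\Lambda_*\le f+e.
\]
Since $p<d$, Lemma \ref{obstacle} applied to $\psi^+/a$ gives $\mean f_H\le C\|f\|_{L^p}$, with $C$ independent of $H$. The same argument for $M\mapsto-H(-M)$ and $-f$ bounds $-\mean f_H$. As $p$ can be taken arbitrarily close to $\kappa(d,K)$, we get $p_-\le\kappa(d,K)$.

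\medskip\noindent\textbf{Step 2} (Pucci's operators). By symmetry it suffices to treat $H=\Pm$. Suppose that \eqref{pminus} holds with exponent $s$. For $\nu\in\R^d$, define
\[
R(\nu)=\inf_{\phi\in C^\infty(\T)}\int_{\T}\bigl(\Pm(\operatorname{diag}\nu+D^2\phi)^+\bigr)^s.
\]
This function is nonnegative, symmetric, and positively homogeneous of degree $s$. For $f=\Pm(I+D^2\phi)^+$ we have $\Pm(D^2\phi)\le f-d\lambda_*$, so $\mean f_H\ge d\lambda_*$. Thus \eqref{pminus} gives $R(1,\dots,1)>0$.

The function $R$ is convex in each variable, and hence continuous. To see this, let $\nu$ and $\nu'$ differ only in the first entry, and let $\phi,\phi'$ be test functions for them. With $\chi$, $\theta$ and $a$ as in the proof of Proposition \ref{propB}, test $R((1-\theta)\nu+\theta\nu')$ with
\[
(\nu_1'-\nu_1)a(x_1)+n^{-2}\bigl[(1-\chi(x_1))\phi(nx)+\chi(x_1)\phi'(nx)\bigr].
\]
Let $n\to\infty$, and then let $\chi$ tend to an indicator function.

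Fix $1\le m<d$, take $\theta=mK/(mK+d-m)$, and put $y_j=R(\nu^{d,j})$. Then $y_0>0$. Also $y_m=0$, because $\Pm(\operatorname{diag}\nu^{d,m})=0$. Suppose for the moment that $R$ is differentiable at $\nu^{d,j}$. Separate convexity gives $\partial_iR\ge\theta(y_j-y_{j+1})$ at each entry equal to $1$, and $-\beta\partial_iR\ge(1-\theta)(y_j-y_{j-1})$ at each entry equal to $-\beta$. By Euler's identity,
\begin{equation}\label{euler}
sy_j\ge\theta(d-j)(y_j-y_{j+1})+(1-\theta)j(y_j-y_{j-1})=:(Ly)_j,\qquad 0\le j<m.
\end{equation}
In general, average $R(t_1\nu_1,\dots,t_d\nu_d)$ against a smooth symmetric density concentrated near $t=(1,\dots,1)$. The average is symmetric, homogeneous and separately convex, and it is smooth where no entry vanishes. So \eqref{euler} holds for it, and in the limit for $R$.

On vectors $(y_0,\dots,y_{m-1})$, extended by $y_m=0$, the operator $L$ is symmetric for the weights $\pi_j$. By \eqref{rec}, the positive vector $z_j=\Kr_j(\xi_m(\theta);\theta,d)$, $j<m$, satisfies $Lz=\xi_m(\theta)z$. Pairing \eqref{euler} with $z$ gives $s\ge\xi_m(\theta)$. Since $m$ is arbitrary, $p_-\ge\kappa(d,K)$.
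\end{proof}

Corollary \ref{cor} follows from Theorems \ref{main} and \ref{explicit}, because $C^{1,1}$ estimates for $F^*$ give $p_+=\infty$.

\begin{remark}
The formula in \cite{CTW} also maximizes over all dimensions up to $d$. This gives the same number as \eqref{kappa}. Indeed, adding a dummy variable cannot decrease $p_-$ for Pucci's operator, so $\kappa(d,K)$ is nondecreasing in $d$ by Theorem \ref{explicit}.
\end{remark}

\end{document}
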